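\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\pb}{p_\bullet}
\newcommand{\pc}{p_\circ}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1\,\,}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{KPZ Fluctuations for a Random Walk on Top of Hammersley's Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk whose drift depends on whether a particle of the stationary Hammersley process lies within distance $r$ of it. We prove that the walk has a velocity at every density, and Gaussian fluctuations whenever this velocity differs from the characteristic speed. Our main result concerns the critical densities, where the two speeds agree. Suppose that particles push the walk to the left and empty space pushes it to the right. Then there is $r_c>0$ such that critical densities exist for $r\leq r_c$, and the fluctuations are at least of order $n^{2/3}$ at the largest of them and at most $n^{2/3+o(1)}$ at the smallest. For $r=r_c$ both bounds hold at the same density, which gives the exponent $2/3$ predicted by Bohr and Pikovsky.
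\end{abstract}

\section{Models and Results}
\subsection{Introduction}
In an asymmetric conservative particle system, correlations are carried along the characteristics of the hydrodynamic equation. For Hammersley's process at density $\lambda$ the characteristic speed is
$$\rho=\rho(\lambda)=\lambda^{-2}\,,$$
and a perturbation made at the origin is found at time $n$ at distance of order $n^{2/3}$ from $\rho n$ \cite{CG2}. A random walk driven by the particles should therefore have two regimes. If its velocity differs from $\rho$, it keeps meeting new parts of the environment and should be diffusive. If its velocity equals $\rho$, it travels with the density fluctuations that push it. For this situation Bohr and Pikovsky \cite{BP} predicted the Kardar--Parisi--Zhang (KPZ) scale $n^{2/3}$.

Pimentel and Viveros \cite{PV} proved a sprinkled decoupling inequality for Hammersley's process, and deduced that the walk leaves the characteristic at a linear rate when $\rho$ lies outside an interval $[\rho_{c-},\rho_{c+}]$. They recorded three conjectures: existence of the velocity, Gaussian fluctuations off the characteristic, and superdiffusive fluctuations on it. We prove the first two for all parameters, and the third for an open set of parameters.

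For symmetric exclusion and independent symmetric walks, the law of large numbers and the central limit theorem hold outside one critical density \cite{HKT,CKR}. On asymmetric exclusion, a law of large numbers is known for walks that outrun every signal of the environment \cite{ABHS}. Conchon-Kerjan and Palaniappan \cite{CP} obtain the velocity at all but countably many densities for a class of environments, and at all but one for independent walks with drift. The critical density is left open in these works. Polynomial lower bounds on the fluctuations are proved in \cite{BHKT} for certain reflection-symmetric environments. We know of no earlier superdiffusive bound for a walk driven by a one-dimensional asymmetric particle system.

\paragraph{\bf The Mechanism} Suppose that the walk stays within $O(n^{2/3})$ of the characteristic with high probability. It then does the same at density $\lambda+Cn^{-1/3}$, because the two environments are statistically comparable in this window. At the new density the characteristic has moved to the left by more than the width of the window, so the walk is visibly faster than it. A finite-size criterion turns this into an inequality between asymptotic speeds. Hence superdiffusivity is forced wherever the velocity, as a function of $\lambda$, passes from above $\rho$ to below $\rho$.

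\subsection{Random Walk on Top of Hammersley's Process (HP)}
The particles of HP live on $\R$ and are moved by a rate one Poisson process of \emph{clocks} on $\R^2$. A clock at $(x,t)$ sends to $x$, at time $t$, the nearest particle on the right of $x$. For each $\lambda>0$ there is a stationary version $(\eta_t)_{t\in\R}$ in which $\eta_t$ is a Poisson process of intensity $\lambda$ \cite{AD}.

Fix $r>0$ and $\pb,\pc\in(0,1)$. A \emph{site} is a point $(x,n)\in\Z^2$ with $x+n$ even. It is \emph{occupied} if $\eta_n((x-r,x+r))>0$, and \emph{vacant} otherwise. Let $U_{x,n}$ be independent uniform variables on $[0,1]$. The \emph{arrow} at an occupied site is $+1$ if $U_{x,n}\leq\pb$ and $-1$ otherwise; at a vacant site we use $\pc$. A \emph{trajectory} is a path that follows the arrows, and $(X_n)$ is the trajectory from the origin. The case $r=1/2$ is the walk of \cite{PV}.

Trajectories never cross, and raising the arrows moves them to the right. The arrows increase with $\eta$ if $\pc\leq\pb$, and decrease with $\eta$ if $\pb\leq\pc$. We write $\P=\P^\lambda$ for the annealed law and set
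$$Y_n=X_n-\rho n\,.$$

\begin{thm}\label{LLN}
For every $\lambda>0$ there is a constant $v(\lambda)$ such that $X_n/n\to v(\lambda)$ almost surely. The sets of densities $\{v>\rho\}$ and $\{v<\rho\}$ are open.
\end{thm}

\begin{thm}\label{CLT}
If $v(\lambda)\neq\rho(\lambda)$, then $(X_n-v n)/\sqrt n$ converges in law under $\P^\lambda$ to a centered Gaussian variable with positive variance.
\end{thm}

We call $\lambda$ \emph{critical} if $v(\lambda)=\rho(\lambda)$. If $\pc\leq\pb$ then $v$ is non-decreasing, so there is at most one critical density. In particular the thresholds $\rho_{c-}$ and $\rho_{c+}$ of \cite{PV} coincide.

\subsection{Fluctuations along the Characteristic}
\begin{thm}\label{Bounds}
Let $\lambda$ be critical.

\noindent{\rm (a)} Assume that $v\leq\rho$ on some interval $(\lambda,\lambda+\epsilon_0)$. Then, for every $x>0$,
\begin{equation}\label{Lower}
\liminf_{n\to\infty}\P^\lambda\Big[\max_{t\leq n}|Y_t|\geq xn^{2/3}\Big]>0\quad\mbox{and}\quad\limsup_{n\to\infty}\frac{\E^\lambda[Y_n^2]}{n^{4/3}}>0\,.
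\end{equation}
{\rm (b)} Assume that $\pb\leq\pc$ and that $v\leq\rho$ on some interval $(\lambda-\epsilon_0,\lambda)$. Then, for every $\chi>2/3$ and $q>0$,
\begin{equation}\label{Upper}
\P^\lambda\Big[\max_{t\leq n}|Y_t|\geq n^{\chi}\Big]=O(n^{-q})\,.
\end{equation}
\end{thm}

Our main result removes the hypotheses on $v$ when the particles and the empty space push the walk in opposite directions.

\begin{thm}\label{KPZ}
Let $\pb\leq1/2<\pc$. There is $r_c\in(0,\infty)$ with the following properties.

\noindent{\rm (i)} For $0<r\leq r_c$, the set of critical densities is non-empty and compact. The bounds \eqref{Lower} hold at its maximum, and \eqref{Upper} holds at its minimum.

\noindent{\rm (ii)} For $r=r_c$, both \eqref{Lower} and \eqref{Upper} hold at every critical density. In particular, at such a density,
$$cn^{2/3}\leq\E\Big[\max_{t\leq n}|X_t-\rho t|\Big]\leq n^{2/3+o(1)}\,.$$
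\end{thm}

If $1/2<\pb\leq\pc$, then $v<\rho$ for $\lambda<1$ and $v>\rho$ for large $\lambda$. So for every $r$ there is a smallest critical density, and \eqref{Upper} holds there.

We do not determine $r_c$, and we do not claim that $r_c\geq1/2$. For $r<r_c$ we do not prove the two bounds at the same density. We also prove no critical fluctuation bound when $\pc<\pb$. Some restriction is necessary, since the walk is diffusive when $\pb=\pc$. Moreover, the simulations of Drossel and Kardar \cite{DK} give the exponent $2/3$ for a particle that moves with the flow, which corresponds to $\pb<\pc$, but slower spreading for one that moves against it.

\subsection{Overview of the Paper}
Section 2 proves decoupling estimates at the KPZ scale. Section 3 establishes the finite-size criterion. Section 4 shows that either the criterion holds or the walk has velocity $\rho$. Theorems \ref{LLN} and \ref{CLT} are proved in Section 5, and Theorems \ref{Bounds} and \ref{KPZ} in Section 6.

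Several ingredients are borrowed. The exit point bound adapts an argument of \cite{EJS} based on an identity of Rains \cite{Ra}, and the chaining is as in \cite{BSS}. Domination through exit points is the method of \cite{PV}. The change of density on a window of width $n^{2/3}$ goes back to \cite{BCS}, and its combination with a finite-size criterion is in the spirit of \cite{CCFS}. The renormalization follows the pattern of \cite{BT,HKT}. The idea that backtracking costs speed comes from \cite{BHT}, and the comparison with independent blocks from \cite{CKR,CP}.

\section{Decoupling at the KPZ Scale}
In this section the constants $c,C$ are uniform for densities in a compact subset of $(0,\infty)$. We write
$$\cE(y,T)=C\exp\big(-cy^3/(T+y)^2\big)\,,$$
where the constants may change from line to line.

\subsection{Graphical Construction and Exit Points}
Let $L((z,s),(x,t))$ be the maximal number of clocks on an increasing path in $(z,x]\times(s,t]$. The process has a height function $h$, with $h(0,0)=0$ and $\eta_t((x,y])=h(y,t)-h(x,t)$, such that
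\begin{equation}\label{Var}
h(x,t)=\max_{z\leq x}\big\{h(z,s)+L((z,s),(x,t))\big\}\quad\mbox{for }s<t\,.
\end{equation}
We use the following facts from \cite{AD,CG1}.
\begin{itemize}
\item[(H1)] The law of $\eta$ is translation invariant and stochastically increasing in $\lambda$. The map $(x,t)\mapsto(\lambda x,t/\lambda)$ sends density $\lambda$ to density $1$. The clocks after time $s$ are independent of the process up to time $s$.
\item[(H2)] The jumps of $h$ on the positive $x$-axis (sources) and on the positive $t$-axis (sinks) are independent Poisson processes of rates $\lambda$ and $1/\lambda$, independent of the clocks in the quadrant. In the quadrant, $h$ is the last-passage time of paths that collect either sources or sinks, and then clocks.
\item[(H3)] The law of the space-time particle paths is invariant under $(x,t)\mapsto(-x,-t)$.
\end{itemize}

Let $Z_s(x,t)$ be the smallest maximizer in \eqref{Var}, with $Z_t(x,t)=x$. We call $s\mapsto Z_s(x,t)$ the \emph{backward path} from $(x,t)$. Crossing of increasing paths gives, with the times suppressed,
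\begin{equation}\label{Quad}
L(z,x')-L(z,x)\leq L(z',x')-L(z',x)\quad\mbox{for }z\leq z'\leq x\leq x'\,.
\end{equation}
Hence $Z_s(x,t)$ is non-decreasing in $x$. Splitting paths at time $s$ then gives $Z_u(x,t)=Z_u(Z_s(x,t),s)$ for $u<s<t$. So backward paths are monotone in time and do not cross.

\begin{lem}\label{Tube}
$\P\big[\sup_{0\leq u\leq T}|Z_{t-u}(x,t)-x+\rho u|>y\big]\leq\cE(y,T)$ for all $y,T>0$.
\end{lem}

\pf{Lemma \ref{Tube}} By scaling take $\lambda=1$. Let $G^{\alpha,\beta}$ be the last-passage time to $(x,t)$ in the quadrant, with sources of rate $\alpha$ and sinks of rate $1/\beta$. Let $N$ be the number of sources in $[0,x]$. If $\alpha=\beta$, then $G-N$ is the flux through $\{x\}\times[0,t]$, a Poisson variable of mean $t/\beta$. Changing the source rate from $\alpha$ to $\beta$ has density $(\beta/\alpha)^Ne^{-(\beta-\alpha)x}$. Therefore
$$\E\big[(\beta/\alpha)^{G^{\alpha,\beta}}\big]=\exp\big((\beta-\alpha)x+t/\alpha-t/\beta\big)\,.$$
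If $Z_0(x,t)\geq0$, some maximal path uses no sink. This remains true after adding sources and deleting sinks, so on this event $G^{\alpha,1}=G^{\alpha,\alpha^2}$ for $\alpha=e^s>1$. By Cauchy--Schwarz,
$$\P[Z_0(x,t)\geq0]\leq\E\big[\alpha^{-G^{\alpha,1}}\big]^{\frac12}\E\big[\alpha^{G^{\alpha,\alpha^2}}\big]^{\frac12}=\exp\big(-(\cosh s-1)(te^{-s}-xe^s)\big)\,.$$
For $x=t-y$ and $s=y/(4t)$ this is at most $e^{-y^3/(96t^2)}$. Exchanging the two axes bounds $\P[Z_0(t+y,t)\leq0]$ in the same way. By translation invariance,
\begin{equation}\label{OnePoint}
\P\big[|Z_0(x,t)-x+t|\geq y\big]\leq2e^{-cy^3/t^2}\quad\mbox{for }0<y\leq t\,.
\end{equation}

To obtain the supremum, enlarge $T$ so that $T\geq y$. Let $J$ be minimal with $T2^{-J}\leq y/2$. Put $y_j=y2^{-j/3}/10$ and $d_j=y_0+\dots+y_j<y/2$. Suppose that the path deviates from the characteristic by at most $d_{j-1}$ at all multiples $u$ of $T2^{1-j}$. For each such $u$, start backward paths from the two points with deviation $\pm d_{j-1}$, and apply \eqref{OnePoint} to them over time $T2^{-j}$. Since backward paths do not cross, the deviation is at most $d_j$ at all multiples of $T2^{-j}$, except with probability $2^{j+1}e^{-c2^jy^3/T^2}$. Sum over $j\leq J$. Between two consecutive multiples of $T2^{-J}$, monotonicity in time allows a further deviation of at most $y/2$.
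\eop

\subsection{Lateral Decoupling, Sprinkling and Change of Density}
For $\kappa\geq0$ let $P=\{(x,t):a\leq x-\kappa t\leq b,\ 0\leq t\leq T\}$. Let $P^y$ be the same set with $a-y$ and $b+y$ in place of $a$ and $b$.

\begin{lem}\label{Local}
There is a function $\hat h$ on $P$, defined without reference to $\lambda$, that depends only on the particles on the base of $P^y$ and the clocks in $P^y$, and has the following property. If $|\kappa-\rho|T\leq y/5$, then $\hat h-h$ is constant on $P$ except with probability $\cE(y,T)$.
\end{lem}

\pf{Lemma \ref{Local}} Define $\hat h$ by \eqref{Var} with $s=0$, allowing only starting points on the base of $P^y$ and clocks in $P^y$. Measure the initial heights from the left end of that base. Consider the backward paths from the two top corners of $P^{y/2}$. By Lemma \ref{Tube}, except with probability $\cE(y,T)$, they stay outside $P$ and inside $P^{9y/10}$. The backward path from any $(x,t)\in P$ lies between them. Join its points along a fine partition of $[0,t]$ by maximal increasing paths. The result is a maximizer for \eqref{Var} that is contained in $P^y$.
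\eop

In particular we have \emph{lateral decoupling}. Take $N$ parallelograms with $\kappa=\rho$ and the same time interval, separated by horizontal gaps larger than $2y$. Then the restrictions of $\eta$ to them can be coupled with independent copies, with failure probability at most $N\cE(y,T)$.

\begin{lem}\label{Sprinkle}
Let $\lambda<\lambda'$ and $\epsilon=\rho(\lambda)-\rho(\lambda')$. Run stationary processes $\eta,\eta'$ of densities $\lambda,\lambda'$ from time $0$, with the same clocks and independent initial conditions. If $\kappa\in\{\rho(\lambda),\rho(\lambda')\}$, $W\leq\epsilon g/4$ and $0\leq T\leq g$, then $\eta\leq\eta'$ on
$$\{(x,t):|x-x_0-\kappa(t-g)|\leq W,\ g\leq t\leq g+T\}$$
except with probability $Ce^{-c\epsilon^3g}$.
\end{lem}

\pf{Lemma \ref{Sprinkle}} Let $y=\epsilon g/8$. Apply Lemma \ref{Tube} on $[0,g+T]$ to $\eta$ along the line $x=x_0+W+y+\rho(\lambda)(t-g)$, and to $\eta'$ along the line $x=x_0-W-y+\rho(\lambda')(t-g)$. With the stated probability, the first backward path passes on the right of the set and the second on its left. At time $0$ the first is on the left of the second, because $2W+4y\leq\epsilon g$. So for $x<x'$ in a horizontal section of the set, $z=Z_0(x',t)\leq Z'_0(x,t)=z'$. By \eqref{Var} and \eqref{Quad},
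$$h(x',t)-h(x,t)\leq L(z,x')-L(z,x)\leq L(z',x')-L(z',x)\leq h'(x',t)-h'(x,t)\,.$$
\eop

An event is \emph{supported} in a set if it depends only on $\eta$ and $U$ in that set.

\begin{lem}\label{Change}
Given $K,\delta>0$, there are $\delta',T_0>0$ such that the following holds for $T\geq T_0$ and $|\lambda'-1|\leq KT^{-1/3}$. If $A$ is supported in $\{|x-t|\leq KT^{2/3},\,0\leq t\leq T\}$ and $\P^1[A]\leq\delta'$, then $\P^{\lambda'}[A]\leq\delta$.
\end{lem}

\pf{Lemma \ref{Change}} Use Lemma \ref{Local} with $\kappa=1$ and $y=sT^{2/3}$, where $s\geq15K$ and $T$ is large. It applies at both densities, with error $Ce^{-cs^3}$. The base of $P^y$ has length at most $4sT^{2/3}$. On this base, the density of the Poisson law of rate $\lambda'$ with respect to that of rate $1$ has second moment at most $e^{4K^2s}$. By Cauchy--Schwarz,
$$\P^{\lambda'}[A]\leq e^{2K^2s}\big(\P^1[A]+Ce^{-cs^3}\big)^{1/2}+Ce^{-cs^3}\,.$$
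Choose $s$ large and then $\delta'$ small.
\eop

\begin{lem}\label{Cones}
Fix $c_0\in(0,1]$ and a sign $\pm$. Let $\mathcal C=\{(x,t):t\geq0,\ \pm(x-\rho t)\geq b+c_0t\}$ with $b\geq1$. The restrictions of $\eta$ to $\mathcal C$ and $-\mathcal C$ can be coupled with independent copies, with failure probability at most $Ce^{-cb}$. The constants depend on $c_0$.
\end{lem}

\pf{Lemma \ref{Cones}} We treat the sign $+$; the other is identical. For $k\geq0$ let $y_k=c_02^kb/4$, and consider the backward path from $(\rho2^kb+y_k,2^kb)$. Except with total probability $\sum_k\cE(y_k,2^kb)\leq Ce^{-cb}$, the $k$th path stays in $\{0<x-\rho t<2y_k\}$ down to time $0$, for every $k$. Then $Z_0>0$ on all of $\mathcal C$. So $\eta$ on $\mathcal C$ agrees with a function of $\eta_0|_{(0,\infty)}$ and of the clocks at positive times.

By (H3), with the same error, $\eta$ on $-\mathcal C$ agrees with a function of $\eta_0|_{(-\infty,0)}$ and of the clocks of the rotated process. These last clocks are determined by $(\eta_t)_{t\leq0}$ and are independent of $\eta_0$. Hence the four objects are independent.
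\eop

\section{Renormalization Scheme and a Finite-Size Criterion}
Let $\Lambda(T)=\lambda^{-5/3}T^{2/3}$ be the KPZ width at time $T$, and let
$$Q(T,W)=\{(x,t):0\leq t\leq T,\ |x-\rho t|\leq5W\}\,.$$
Let $G^+(T,W)$ be the event that $Y_T\geq W$ after all arrows outside $Q(T,W)$ have been set to $-1$. This event is increasing in the arrows, depends only on those in $Q(T,W)$, and implies $Y_T\geq W$. Define $G^-(T,W)$ symmetrically, with arrows $+1$ outside and $Y_T\leq-W$.

The estimates of Section 2 hold on both sides of the characteristic. So each statement below has a \emph{mirror image}, in which left and right are exchanged, with the same proof.

We write $\phi(n)$ for any bound of the form $C\exp(-e^{c\sqrt{\log n}})$. Such bounds are stable under multiplication by polynomials and under summation of tails. The walk is \emph{right-ballistic} at $\lambda$ if $\P^\lambda[Y_n\leq c_0n]\leq\phi(n)$ for some $c_0>0$.

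\begin{prop}\label{Criterion}
For each $K\geq1$ there are $\delta,T_0>0$, depending only on $K$, with the following property. Let $T\geq T_0\lambda$ be an even integer, and suppose that $\Lambda(T)\leq W\leq K\Lambda(T)$ and $W\geq100(1+r)$. If $\P^\lambda[G^+(T,W)]\geq1-\delta$, then the walk is right-ballistic at every density in a neighborhood of $\lambda$.
\end{prop}

\pf{Proposition \ref{Criterion}} \emph{Cells.} Choose even integers $D\in[\rho T,\rho T+2)$ and $W_0\in[W/2,W/2+2)$, and put $z_{i,j}=(iW_0+jD,jT)$. Call the cell $(i,j)$ \emph{open} if the translate of $G^+(T,W)$ by $z_{i,j}$ occurs. In that case, a trajectory weakly on the right of $z_{i,j}$ is weakly on the right of $z_{i+1,j+1}$ after $T$ steps.

We use the affine coordinates in which $z_{i,j}$ is $(i,j)$. The openness of $(i,j)$ is supported in $[i-13,i+13]\times[j,j+1]$. At density $\lambda'$ the characteristic has slope $s(\lambda')=(\rho(\lambda')T-D)/W_0$, and $|s(\lambda)|\leq1/25$. We only use densities with $|s|\leq1/4$.

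Rescale by (H1) so that $\lambda=1$. If $T_0$ is large, then $T^{2/3}/2\leq W_0\leq T$, and the densities in use lie in $[1/2,2]$ and within $KT^{-1/3}$ of $1$. The two bounds on $W_0$ show that lateral decoupling and Lemma \ref{Sprinkle} hold in cell coordinates with absolute constants. By Lemma \ref{Change}, a suitable choice of $\delta$ and $T_0$ makes the probability of a closed cell as small as we wish, at all densities in use.

\emph{Scales.} A \emph{route} of length $\ell$ from $(i,j)$ is a sequence of open cells $(i_m,j+m)$, $0\leq m<\ell$, with $i_0\leq i$ and $i_{m+1}\leq i_m+1$. It \emph{ends} at $i_{\ell-1}+1$. A trajectory that starts weakly on the right of $z_{i,j}$ finishes weakly on the right of the end of the route. For $k\geq k_0$, where $k_0$ is a large absolute constant, set
$$\ell_k=2^{k^2},\qquad N_k=\ell_{k+1}/\ell_k=2^{2k+1},\qquad u_{k_0}=1,\qquad u_{k+1}=u_k-4k^6/N_k\,.$$
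Then $u_k\geq1/2$. Call $(i,j)$ \emph{$k$-good} if it has a route of length $\ell_k$ with all $i_m\geq i-\ell_k$ that ends at or beyond $i+u_k\ell_k$. Otherwise call it \emph{$k$-bad}. This event is supported in $[i-2\ell_k,i+2\ell_k]\times[j,j+\ell_k]$.

Consider the points $(i',j+m\ell_k)$ with $|i'-i|\leq\ell_{k+1}$ and $0\leq m<N_k$. We claim that if $(i,j)$ is $(k+1)$-bad, then two of these points are $k$-bad and at sup-distance larger than $k^3\ell_k$. Suppose not, and build a route from $(i,j)$ in $N_k$ stages. If the current point is $k$-bad, first move left by $k^3\ell_k+1$, which leads to a $k$-good point. Then use the route of the current point and advance by $\lceil u_k\ell_k\rceil$. At most $k^3+1$ stages need a move to the left, so the total loss is at most $4k^6\ell_k$. Thus $(i,j)$ is $(k+1)$-good, which proves the claim.

\emph{Recursion.} Fix $\lambda'$ with $|s(\lambda')|\leq1/10$. Define $\lambda_k$ by $s(\lambda_k)=s(\lambda')\pm\sum_{m\geq k}m^{-2}$, with the sign for which $\lambda_k$ gives smaller arrows than $\lambda'$. Let $p_k$ be the $\P^{\lambda_k}$-probability that a given point is $k$-bad. We work at density $\lambda_{k+1}$ and consider two points as in the claim.

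If their times differ by at most $k^3\ell_k$, then their supports lie in characteristic parallelograms of duration at most $2k^3\ell_k$, separated by a gap of at least $k^3\ell_k/2$. Lateral decoupling applies with error $Ce^{-c\ell_k}$.

Otherwise the supports are separated in time by $g\geq(k^3-1)\ell_k$. At the top of the earlier support, start a process of density $\lambda_k$ from an independent configuration, with the same clocks. It is independent of the past. By Lemma \ref{Sprinkle} with $\epsilon=k^{-2}$, its arrows are below the true ones on the later support, except with probability $Ce^{-ck^{-6}\ell_k}$.

In both cases the two points are bad with probability at most $p_k^2$ plus the error. Hence
$$p_{k+1}\leq\ell_{k+1}^4\big(p_k^2+Ce^{-ck^{-6}\ell_k}\big)\,.$$
For $k_0$ large, this propagates the bound $p_k\leq\exp(-(3/2)^k)$. The bound holds at $k_0$ for our choice of $\delta$, because $p_{k_0}$ is at most $\ell_{k_0}$ times the probability of a closed cell.

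Finally let $\ell_{k+1}T\leq n<\ell_{k+2}T$. Under $\P^{\lambda'}$, the points $(m\lceil u_k\ell_k\rceil,m\ell_k)$, $m<N_kN_{k+1}$, are all $k$-good except with probability $2^{4k+4}p_k\leq\phi(n)$. On this event $X_n\geq n(D+W_0/2)/T-o(n)$, while $\rho(\lambda')\leq(D+W_0/10)/T$.
\eop

We say that $(F^+)$ holds at $\lambda$ if $\P^\lambda[G^+(T,W)]\to1$ along a sequence with $T\to\infty$ even and $\Lambda(T)\leq W\leq2\Lambda(T)$. Define $(F^-)$ in the same way. By Proposition \ref{Criterion}, $(F^+)$ implies that the walk is right-ballistic near $\lambda$.

\section{Crossings of Characteristic Strips}
Fix $\lambda$, and let $V=1+\rho$, which bounds the steps of $Y$. We write $Y$ for the coordinate $x-\rho t$ along any trajectory. Let $S(y,w)=\{y\leq x-\rho t\leq y+w\}$.

A \emph{$+$crossing} of $S(y,w)$ is a piece of trajectory on an interval $[s,t]$ with $Y_s\leq y$, $Y_t\geq y+w$, and $y<Y_n<y+w$ for $s<n<t$. A \emph{$-$crossing} goes the other way. A crossing lasts at least $w/V$, and uses only arrows within distance $V$ of the strip. Since trajectories do not cross,
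\begin{equation}\label{Disjoint}
\mbox{a $+$crossing and a $-$crossing of one strip have disjoint open time intervals.}
\end{equation}
Define
\begin{align*}
A^\pm(w,t)&=\sup_y\P[S(y,w)\mbox{ has a $\pm$crossing within }[0,t]]\,,\\
B^\pm(w,t)&=\sup_y\P[S(y,w)\mbox{ has no $\pm$crossing within }[0,t]]\,.
\end{align*}
The suprema also cover all integer shifts in time. For integer $t\geq1$, real $M\geq1$ and large $w$,
\begin{align}
A^-(w,Mt)&\leq(M+1)\big(A^-(w,3t)+B^+(w,t)\big)\,,\label{Time}\\
A^-(3w,t)&\leq A^-(w,t)^2+\cE(w,t)\,.\label{Space}
\end{align}
To see \eqref{Time}, take a $-$crossing that starts in $[jt,(j+1)t)$. Either it ends by time $(j+3)t$, or by \eqref{Disjoint} there is no $+$crossing within $[(j+1)t,(j+2)t]$. Inequality \eqref{Space} is lateral decoupling for the two outer thirds of the strip. For $W\geq V$ we also have
\begin{equation}\label{Box}
\P[G^+(T,W)]\geq1-2A^-(W,T)-B^+(4W,T)\,.
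\end{equation}
Indeed, suppose that within $[0,T]$ the strips $S(-W,W)$ and $S(W,W)$ have no $-$crossing, and that $S(-2W,4W)$ has a $+$crossing. Whatever the arrows outside $Q(T,W)$, the walk then stays above $-W$, is pushed to $2W$, and never returns to $W$.

\subsection{A Polynomial Criterion}
\begin{lem}\label{Poly}
Let $a\in(0,1/2)$. Suppose that for a sequence $w\to\infty$ there are integers $1\leq t\leq w^{3/2-a}$ with $A^-(w,3t)\leq w^{-a}$ and $B^+(w^{1+a},t)\leq w^{-a}$. Then $(F^+)$ holds.
\end{lem}

\pf{Lemma \ref{Poly}} Let $t^*=\lfloor w^{3/2-a/10}\rfloor$. Suppose that $A^-(w',3t')\leq w^{-a}$ for some $w\leq w'\leq w^{1+a}$ and $t\leq t'\leq t^*$. By monotonicity, $B^+(w',t')\leq w^{-a}$. Put $t''=\min\{\lfloor w^{a/3}t'\rfloor,t^*\}$. Then \eqref{Time} gives $A^-(w',3t'')\leq Cw^{-2a/3}$, and \eqref{Space} gives
$$A^-(3w',3t'')\leq Cw^{-4a/3}+Ce^{-cw^{a/5}}\leq w^{-a}\,.$$
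After a number of steps bounded in terms of $a$, we obtain $A^-(W,3t^*)\leq w^{-a}$ with $w\leq W\leq C_aw$. Choose $T$ even with $\Lambda(T)\leq W\leq2\Lambda(T)$. Then $t\leq T\leq w^{a/3}t^*$ for large $w$. One more use of \eqref{Time} gives $A^-(W,T)\to0$, and $B^+(4W,T)\leq w^{-a}$. Conclude by \eqref{Box}.
\eop

\subsection{Mean Crossing Times}
Let $\tau(y,w)$ be the first time $t$ such that $S(y,w)$ has a $+$crossing within $[0,t]$. For positive integers $w,M$ put
$$\mu(w,M)=\sup_y\E[\tau(y,w)\wedge Mw]/w\ \geq\ 1/V\,.$$

\begin{lem}\label{Mean}
The limit $\mu(M)=\lim_w\mu(w,M)$ exists. For large $w$, we have $\mu(w,M)\leq2\mu(M)$ for all $M\leq w^{0.4}$. For fixed $M$ and $\theta>0$, and large $w$,
\begin{equation}\label{Conc}
\sup_y\P\big[\tau(y,w)\leq(\mu(M)-\theta)w\big]\leq e^{-w^c}\,.
\end{equation}
\end{lem}

\pf{Lemma \ref{Mean}} Let $M\leq w^{0.4}$ and $w^{1.02}\leq W\leq w^{1.05}$. Inside $S(y,W)$, place from left to right $N\geq(1-Cw^{-0.01})W/w$ strips $S_1,\dots,S_N$ of width $w+2$, separated by gaps $3w^{0.99}$. Let $t_0=0$. Let $t_j$ be the first time at which a $+$crossing of $S_j$ started at or after $t_{j-1}$ is complete, or $t_{j-1}+Mw$ if that is smaller. A crossing of $S(y,W)$ crosses the $S_j$ in order, so
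$$\tau(y,W)\wedge MW\geq t_N\,.$$
Only times up to $NMw\leq w^{1.45}$ are involved. By lateral decoupling we may replace the arrows in the $N$ strips by independent copies, with error $Ce^{-cw^{0.07}}$. At any starting time, $S_j$ contains a lattice translate of any prescribed strip of width $w$. So, given the earlier strips, $t_j-t_{j-1}$ lies in $[0,Mw]$ and has mean at least $w\mu(w,M)$. Hence
$$\mu(W,M)\geq(1-Cw^{-0.01})\,\mu(w,M)\,.$$
Every sufficiently large $W$ can be reached from $w$ by a chain of such steps, and the errors are summable along the chain. Thus $\liminf_W\mu(W,M)\geq(1-Cw^{-0.01})\mu(w,M)$, which proves the first two assertions. Azuma's inequality for $t_N$, with $w=\lfloor W^{1/1.03}\rfloor$, gives \eqref{Conc} at width $W$.
\eop

\begin{prop}\label{Dichotomy}
Either $(F^+)$ holds, or $\limsup_nY_n/n\leq0$ almost surely.
\end{prop}

\pf{Proposition \ref{Dichotomy}} Let $\mu^*=\sup_M\mu(M)$. If $\mu^*=\infty$, then \eqref{Conc} and Borel--Cantelli give $\tau(0,w)/w\to\infty$, so $\limsup Y_n/n\leq0$. Assume now that $\mu^*<\infty$. By Markov's inequality, for large $w$,
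\begin{equation}\label{Barrier}
B^+(w,Mw)\leq2\mu^*/M\quad\mbox{for }M\leq w^{0.4}\,.
\end{equation}

We first show that $A^-(w,M_0w)\to0$ for each fixed $M_0$. Let $F_y$ be the event that a $-$crossing of $S(y,w)$ starts in $[0,w/(2V)]$ and ends by time $(M_0+1)w$. Fix a small $\theta>0$, and choose $M\geq\mu^*+1$ with $\mu(M)>\mu^*-\theta$. By \eqref{Conc} and a union bound, with probability tending to one uniformly in $y$, the following holds: for every $t\leq(M_0+1)w$, no $+$crossing started at or after $t$ is complete before $t+(\mu^*-2\theta)w$.

On $F_y$, by \eqref{Disjoint}, a $+$crossing that starts at a non-negative time can only start after the $-$crossing has ended. That happens at time $w/V$ or later, so then $\tau(y,w)\geq(\mu^*-2\theta+1/V)w$. Taking expectations,
$$\mu^*\geq\mu(M)\geq\mu^*-2\theta+V^{-1}\limsup_w\sup_y\P[F_y]\,.$$
Hence $\sup_y\P[F_y]\to0$. A union bound over boundedly many time windows gives $A^-(w,M_0w)\to0$.

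Let $H(w,M)$ be the statement $A^-(w,9Mw)\leq M^{-1/2}$. Suppose that it holds with $M\leq w^{0.4}$, and let $M\leq M'\leq M^{5/4}$. By \eqref{Space}, $A^-(3w,9Mw)\leq2/M$. By \eqref{Time} with $t=3Mw$, and \eqref{Barrier},
$$A^-(3w,27M'w)\leq CM'/M^2\leq(M')^{-1/2}\,,$$
provided that $M$ exceeds a constant depending on $\mu^*$. So $H(w,M)$ implies $H(3w,M')$.

Fix such an $M_0$. By the first step, $H(w_0,M_0)$ holds for large $w_0$. Therefore $H(w_j,M_j)$ holds for
$$w_j=3^jw_0\,,\qquad M_{j+1}=\big\lfloor\min\{M_j^{5/4},w_{j+1}^{0.4}\}\big\rfloor\,.$$
Eventually $M_j=\lfloor w_j^{0.4}\rfloor$. Together with \eqref{Barrier}, this verifies the hypothesis of Lemma \ref{Poly} with $a=0.05$ and $t=3M_jw_j$.
\eop

\section{Velocity and Gaussian Fluctuations}
By Proposition \ref{Dichotomy} and its mirror image, either $Y_n/n\to0$ almost surely, or one of $(F^\pm)$ holds. In the second case the walk is ballistic at all nearby densities. So Theorems \ref{LLN} and \ref{CLT} follow once we prove the strong law and the central limit theorem for a ballistic walk.

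Assume that $\P[Y_n\leq3c_0n]\leq\phi(n)$, which forces $\rho+3c_0\leq1$. For large $b$, let $g$ be the smallest even integer with $c_0g\geq4b$. Let $d$ be the smallest even integer with $d\geq(\rho+2c_0)g$, so that $d\leq g-2$. (In the mirror case, $d$ is the largest even integer not exceeding $\min\{g,(\rho-2c_0)g\}$, and $x-g$ plays the role of $x+g$ below.) For a site $(x,m)$, let $\Gamma_x$ be the pair of trajectories from $(x+d,m+g)$ and $(x+g,m+g)$.

\begin{lem}\label{Fresh}
For every site $(x,m)$ with $m\geq0$ and every measurable set $A$,
\begin{align*}
\P\big[X_m=x,\ X_{m+g}\notin[x+d,x+g]\big]&\leq\phi(b)\,,\\
\big|\P[X_m=x,\,\Gamma_x\in A]-\P[X_m=x]\,\P[\Gamma_x\in A]\big|&\leq\phi(b)\,.
\end{align*}
\end{lem}

\pf{Lemma \ref{Fresh}} The first bound is ballisticity of the trajectory from $(x,m)$. For the second, measure $Y$ from $(x,m)$.

A trajectory that arrives at $(x,m)$ with $Y_{m-n}>b-c_0n$ must have $n\geq cb$. For each $n$ it has at most $n+1$ possible starting points. By ballisticity and a union bound, except with probability $\phi(b)$, all trajectories that arrive at $(x,m)$ satisfy $Y_t\leq b-c_0(m-t)$ for $t\leq m$. Likewise, except with probability $\phi(b)$, both trajectories of $\Gamma_x$ satisfy
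$$Y_t\geq2c_0g+c_0(t-m-g)-b\geq3b+c_0(t-m)\,.$$
Up to this error, the two events are therefore determined by the arrows in these two regions. Apply Lemma \ref{Cones} with apex $(x+2b,m)$ and $b/2$ in place of $b$.
\eop

\pf{Theorems \ref{LLN} and \ref{CLT}} \emph{Approximate additivity.} For large $N=m+n$ take $b=\exp((\log\log N)^3)$, so that $\phi(b)\leq N^{-10}$. On $\{X_m=x\}$, the position $X_{m+g+n}$ lies between the two trajectories of $\Gamma_x$, apart from the error in Lemma \ref{Fresh}. Sum over $x$, and let $X'$ be an independent copy of $X$. For all real $u$ we get
$$\P[X_m+X_n'\leq u-Cb]-N^{-8}\leq\P[X_{N}\leq u]\leq\P[X_m+X_n'\leq u+Cb]+N^{-8}\,.$$
Both variables are bounded by $N$. The quantile coupling therefore gives, for the quadratic Wasserstein distance $\mathsf d$,
\begin{equation}\label{Add}
\mathsf d(X_{m+n},X_m+X_n')\leq\beta_{m+n}\,,\qquad\beta_N=C\exp\big((\log\log(N+16))^3\big)\,.
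\end{equation}
The same bound holds for the centered variables.

Recall that if $|f_{m+n}-f_m-f_n|\leq C(m+n)^{3/4}$ for all $m,n$, then $f_n/n$ converges to a finite limit \cite{Ha}. Hence $\E[X_n]/n$ has a limit $v\geq\rho+3c_0$. Repeated doubling in \eqref{Add} gives $|\E[X_n]-vn|\leq C\beta_n$.

Now halve $n$ repeatedly, $k$ times. Independent centered coupling errors add in quadrature. So $X_n-\E[X_n]$ is within distance $3\cdot2^{k/2}\beta_n$ of a sum of $2^k$ independent centered copies of $X_{\lfloor n/2^k\rfloor}$ or $X_{\lceil n/2^k\rceil}$.

Put $\sigma_n^2=\Var(X_n)$. The choice $2^k\asymp n$ gives $\sigma_n\leq C\beta_n\sqrt n$. By \eqref{Add}, $|\sigma_{m+n}^2-\sigma_m^2-\sigma_n^2|\leq C(m+n)^{3/4}$, so $\sigma_n^2/n$ has a finite limit $\sigma^2$. Chebyshev's inequality along the perfect squares gives the strong law. With $2^k\asymp n^{2/3}$, the coupling error and each summand are $o(\sqrt n)$. Lindeberg's theorem then gives the central limit theorem with variance $\sigma^2$.

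\emph{Positivity of the variance.} Suppose that $\sigma=0$. Iterating $\sigma_n\leq(\sigma_{2n}+\beta_{2n})/\sqrt2$ gives $\sigma_n\leq C\beta_n$. Fix a large $N$, and now take $b=\sqrt{\log N}$, so that $\phi(b)\leq\beta_N^{-4}$.

A single walk can be generated with one uniform variable $U_t$ for each time $t$. Take a block $J=[m,m+g)\subseteq[0,N)$. Let $F_J^+$ be the event that $U_t\leq\min\{\pb,\pc\}$ for all $t\in J$, and $F_J^-$ the event that $U_t>\max\{\pb,\pc\}$ for all $t\in J$. Each has probability at least $e^{-Cg}=N^{-o(1)}$, and forces all the steps in $J$. Set $\Delta=\E[X_N|F_J^+]-\E[X_N|F_J^-]$. In the arrow construction, $\Delta$ is the mean gap at time $N$ between the trajectories from $(X_m\pm g,m+g)$. So it is at least the probability that the two trajectories of $\Gamma_{X_m}$ have not met by time $N$.

For deterministic $x$, the gap of $\Gamma_x$ at time $N$ has mean $g-d\geq2$ and $L^2$ norm at most $C\beta_N$. It is therefore positive with probability at least $c\beta_N^{-2}$. With probability at least $3/4$, $X_m$ lies in a fixed set of $C\beta_N$ sites. By Lemma \ref{Fresh},
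$$\Delta\geq c\beta_N^{-2}-C\beta_N\phi(b)=N^{-o(1)}\,.$$
The blocks $U_J$ are independent for disjoint $J$. Hence $\sigma_N^2\geq\sum_J\Var(\E[X_N|U_J])\geq N^{1-o(1)}$, which contradicts $\sigma_N\leq C\beta_N$.
\eop

\section{Multiscale Analysis along the Characteristic}
\subsection{Proof of Theorem \ref{Bounds}(a)}
Fix $x\geq2$. For a large even $T$ let $W=x\Lambda(T)$ and
$$A=\Big\{\max_{t\leq T}|Y_t|\leq W\Big\}\,.$$
This event is supported within distance $W+r$ of the characteristic. Define $\lambda'>\lambda$ by $\rho(\lambda')=\rho(\lambda)-2W/T$, so that $\lambda'-\lambda\leq CxT^{-1/3}$. On $A$,
$$-W\leq X_t-\rho(\lambda')t\leq3W\ \mbox{ for all }t\leq T\,,\qquad X_T-\rho(\lambda')T\geq W\,.$$
So $A$ is contained in the event $G^+(T,W)$ for the density $\lambda'$.

Let $\delta$ be given by Proposition \ref{Criterion} with $K=2x$. By Lemma \ref{Change} and scaling, there is $\delta'>0$, independent of $T$, such that $\P^\lambda[A^c]\leq\delta'$ implies $\P^{\lambda'}[A^c]\leq\delta$. In that case Proposition \ref{Criterion} gives $v(\lambda')>\rho(\lambda')$, which is excluded once $\lambda'<\lambda+\epsilon_0$. Therefore $\P^\lambda[A^c]>\delta'$ for all large even $T$. This proves the first part of \eqref{Lower}.

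For the second part, suppose that $a(n)=n^{-4/3}\E[Y_n^2]\to0$. Let $T=2^J$ and $d_j=T^{2/3}2^{-j/10}$ for $0\leq j\leq J$, so that $\sum_jd_j\leq15T^{2/3}$. At each multiple of $T2^{-j}$, choose $C2^{j/10}$ sites with spacing at most $d_j$ that cover $\{|Y|\leq31T^{2/3}\}$. Require that, along the trajectory from each of them, $Y$ changes by at most $d_j$ over $T2^{-j}$ steps. By Chebyshev's inequality, some requirement fails with probability at most
$$C\sum_{j\leq J}2^{j}\,2^{j/10}\,2^{j/5}\,2^{-4j/3}\,a(T2^{-j})=C\sum_{j\leq J}2^{-j/30}a(T2^{-j})\,,$$
which tends to zero. If none fails, then by ordering any trajectory in $\{|Y|\leq30T^{2/3}\}$ changes by at most $2d_j$ over such a period. The binary expansion of $t$ now gives $|Y_t|\leq30T^{2/3}$ for all $t\leq T$. This contradicts the first part.
\eop

\subsection{Proof of Theorem \ref{Bounds}(b)}
Write $\P_\epsilon=\P^{\lambda-\epsilon}$, and keep $Y_t=X_t-\rho(\lambda)t$ under all these measures. Since $\pb\leq\pc$, the arrows increase with $\epsilon$. By hypothesis,
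\begin{equation}\label{Lip}
v(\lambda-\epsilon)-\rho(\lambda)\leq C\epsilon\quad\mbox{for small }\epsilon\geq0\,.
\end{equation}
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-q})$ for every $q$.

\begin{lem}\label{Blocks}
Let $g\leq T\leq n$ be positive integers and $0\leq a\leq Vg$. Let $0\leq\epsilon<\epsilon'$ be small, with $(\epsilon'-\epsilon)^3g\geq n^c$ for a fixed $c>0$.

\noindent{\rm (i)} Suppose that $Y_g\leq a$ w.o.p.\ under $\P_\epsilon$. Then there are i.i.d.\ variables $\zeta_i$, distributed as $Y_T$ under $\P_{\epsilon'}$, such that w.o.p.\ under $\P_\epsilon$,
$$Y_{j(T+g)}\leq\sum_{i\leq j}(\zeta_i+a+2)\quad\mbox{for all }j\leq n/(T+g)\,.$$
{\rm (ii)} Suppose that $Y_g\geq-a$ w.o.p.\ under $\P_{\epsilon'}$. Then likewise $Y_{j(T+g)}\geq\sum_{i\leq j}(\zeta_i-a-2)$ w.o.p.\ under $\P_{\epsilon'}$, with the $\zeta_i$ distributed as $Y_T$ under $\P_\epsilon$.
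\end{lem}

\pf{Lemma \ref{Blocks}} We prove (i); the proof of (ii) is symmetric. At time $t=(i-1)(T+g)$, start an auxiliary process of density $\lambda-\epsilon'$ from an independent configuration, with the same clocks. At time $t+g$, start a trajectory in it from the leftmost site whose $Y$ coordinate is at least $Y_t+a$. Let $\zeta_i$ be the increment of its $Y$ coordinate over $T$ steps. The starting site is known at time $t$. So, given the past up to time $t$, $\zeta_i$ has the required law.

By a union bound over the position $X_t$, w.o.p.\ the true walk is weakly on the left of the starting site at time $t+g$. Apply Lemma \ref{Sprinkle} around each of the $O(n^2)$ relevant sites. It shows that w.o.p.\ the auxiliary arrows dominate the true ones during $[t+g,t+g+T]$. The claim follows by ordering.
\eop

\emph{A bound on the mean.} Let $f(\epsilon,n)=\E_\epsilon[Y_n]/n$. Taking expectations in (ii) gives
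\begin{equation}\label{MeanStep}
f(\epsilon',n)\geq\frac{\E_\epsilon[Y_T]-a-2}{T+g}-\frac{CT}n\,.
\end{equation}
Choose $g=\lceil\sqrt T\rceil$, $n=T^2$, $\epsilon'=\epsilon+T^{-1/7}$, and the deterministic bound $a=Vg$. This yields $f(\epsilon+T^{-1/7},T^2)\geq f(\epsilon,T)-CT^{-1/2}$, uniformly in small $\epsilon$. Iterate, and use monotonicity in $\epsilon$, Theorem \ref{LLN} and \eqref{Lip}. For large $T$ we get
\begin{equation}\label{MeanBound}
f(\epsilon,T)\leq v(\lambda-\epsilon-2T^{-1/7})-\rho(\lambda)+CT^{-1/2}\leq C(\epsilon+T^{-1/7})\,.
\end{equation}

\emph{The exponents.} Fix $\theta\in(0,1/10)$ and put $\epsilon_n=n^{-1/3+\theta}$. Define
\begin{align*}
\chi_+&=\inf\Big\{\gamma\geq0:\max_{t\leq n}Y_t\leq n^\gamma\mbox{ w.o.p.\ under }\P_{\epsilon_n}\Big\}\,,\\
\chi_-&=\inf\Big\{\gamma\geq0:\min_{t\leq n}Y_t\geq-n^\gamma\mbox{ w.o.p.\ under }\P_0\Big\}\,.
\end{align*}
Let $\chi^*=\max\{\chi_+,\chi_-\}\leq1$. Since $\theta$ is arbitrary, it suffices to prove that $\chi^*\leq2/3+\theta$. Suppose that $\chi^*>2/3+\theta$.

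\emph{Step 1: $\chi_+<\chi^*$.} Take a small $\kappa>0$ and set
$$T=\lfloor n^{1-\theta}\rfloor\,,\qquad g=\lfloor n^{1-2\theta}\rfloor\,,\qquad a=\min\{g^{\chi^*+\kappa},Vg\}\,.$$
Then $\epsilon_n^3g\asymp n^\theta$, and $3\epsilon_n\leq\epsilon_{2T}$ for large $n$. By monotonicity, under every $\P_\epsilon$ with $0\leq\epsilon\leq3\epsilon_n$, we have w.o.p.\ that $|Y_g|\leq a$ and $\max_{t\leq2T}|Y_t|\leq CT^{\chi^*+\kappa}$.

Apply \eqref{MeanStep} with $\epsilon=2\epsilon_n$, $\epsilon'=3\epsilon_n$ and $n^7$ in place of $n$. Bounding its left side by \eqref{MeanBound} gives
$$\E_{2\epsilon_n}[Y_T]\leq CT\epsilon_n+a+2\,.$$
Now use Lemma \ref{Blocks}(i) with $\epsilon=\epsilon_n$ and $\epsilon'=2\epsilon_n$. Apply Hoeffding's inequality to the $\zeta_i$, truncated at $\pm CT^{\chi^*+\kappa}$. Increments inside a block are controlled by a union bound over its starting site. Hence, w.o.p.\ under $\P_{\epsilon_n}$,
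$$\max_{t\leq n}Y_t\leq Cn\epsilon_n+C\frac nT\,g^{\chi^*+\kappa}+n^\kappa\Big(\frac nT\Big)^{1/2}T^{\chi^*+\kappa}\,.$$
The three exponents are at most
$$2/3+\theta\,,\qquad\chi^*-\theta(2\chi^*-1)+\kappa\,,\qquad\chi^*-\theta(\chi^*-1/2)+2\kappa\,.$$
For small $\kappa$ they are all less than $\chi^*$. Thus $\chi_+<\chi_-=\chi^*$.

\emph{Step 2: this asymmetry makes the walk ballistic.} We work under $\P_0$. Choose $\max\{\chi_+,2/3\}<\alpha<\beta<\chi_-$. Then choose $a'\in(0,1/2)$ with $\alpha(1+3a')<\beta$ and $\alpha(3/2-a')>1$. Put $w=n^\alpha$ and $W=w^{1+a'}$. A union bound over $O(n)$ starting sites gives $A^+(w,3n)\leq w^{-a'}$ for large $n$.

By the definition of $\chi_-$, there is $q$ such that $\P_0[\min_{t\leq n}Y_t<-n^\beta]\geq n^{-q}$ for infinitely many $n$. On this event, within $[0,n]$, there are $-$crossings of $N\geq cw^{2a'}$ fixed strips of width $W+2$, separated by gaps $W$. Each strip is crossed with probability at most $1-B^-(W,n)$. Since $\alpha>2/3$, lateral decoupling holds w.o.p. Hence
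$$\big(1-B^-(W,n)\big)^N\geq n^{-q}/2\,,\quad\mbox{so that}\quad B^-(W,n)\leq C\frac{\log n}N\leq w^{-a'}\,.$$
The mirror image of Lemma \ref{Poly}, with $t=n$, gives $(F^-)$. Then $v(\lambda)<\rho(\lambda)$, which contradicts criticality.
\eop

\subsection{Proof of Theorem \ref{KPZ}}
For $\lambda<1$ we have $v\leq1<\rho$, so we consider $\lambda\geq1$. First suppose that the arrows are i.i.d.\ with mean $\rho-\nu$, where $\nu>0$, $W\geq2$ and $\nu T\geq10W$. Hoeffding's inequality gives $A^+(W,T)\leq2(T+1)e^{-2\nu W}$ and $B^-(4W,T)\leq e^{-\nu^2T/8}$. By the mirror image of \eqref{Box},
\begin{equation}\label{Homog}
\P[G^-(T,W)]\geq1-4(T+1)e^{-2\nu W}-e^{-\nu^2T/8}\,.
\end{equation}
The same bound holds for $G^+$ when the mean is $\rho+\nu$.

\emph{Large density or large radius.} Fix $r_1>0$, and let $r\geq r_1$. Put $R=\lambda(1+r)$, $T=2\lceil R^{12}\rceil$ and $W=\Lambda(T)$, so that $R^6\leq W\leq CR^8$. The probability that $Q(T,W)$ contains a vacant site is at most $CR^{20}e^{-2r\lambda}\leq CR^{20}e^{-cR}$. If it contains none, its arrows agree with i.i.d.\ arrows of mean $2\pb-1\leq0$, for which $\nu\geq\rho\geq R^{-2}$. By \eqref{Homog}, $\P^\lambda[G^-(T,W)]\to1$ as $R\to\infty$. The constants in Proposition \ref{Criterion} do not depend on $\lambda$ or $r$. Hence there is $R_0=R_0(r_1)$ such that
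\begin{equation}\label{Large}
v(\lambda)<\rho(\lambda)\quad\mbox{whenever }r\geq r_1\mbox{ and }\lambda(1+r)\geq R_0\,.
\end{equation}

\emph{Small radius.} Fix $\lambda$ with $\rho(\lambda)<2\pc-1$, and let $\delta$ be given by Proposition \ref{Criterion} with $K=1$. By \eqref{Homog}, we can fix a large even $T$ such that i.i.d.\ arrows of mean $2\pc-1$ give $G^+(T,\Lambda(T))$ probability at least $1-\delta/2$. For small $r$, all sites of the box are vacant with probability at least $1-\delta/2$. Thus $v(\lambda)>\rho(\lambda)$ for small $r$.

\emph{The threshold.} Since $\pb<\pc$, the velocity is non-increasing in $r$. If $v(\lambda)\neq\rho(\lambda)$, then one of $(F^\pm)$ holds by Proposition \ref{Dichotomy}. For fixed $T$ and $W$, the probabilities of $G^\pm(T,W)$ are continuous in $r$. By Proposition \ref{Criterion} and monotonicity in $r$, the conditions $v>\rho$ and $v<\rho$ are therefore open in $(\lambda,r)$.

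Consider the set of radii $r$ for which $v>\rho$ at some density. It is open, non-empty, closed under decreasing $r$, and bounded by \eqref{Large}. So it equals $(0,r_c)$ for some $r_c\in(0,\infty)$.

Let $r<r_c$. Then $v<\rho$ for small and for large $\lambda$, and $v>\rho$ somewhere in between. By openness and connectedness, the critical set is non-empty and compact, and $v<\rho$ below its minimum and above its maximum. Theorem \ref{Bounds} gives (i) in this case.

Let $r=r_c$. Then $v\leq\rho$ at all densities, so both parts of Theorem \ref{Bounds} apply at every critical density. The critical set is compact by \eqref{Large}, and it remains to show that it is non-empty. Take $r_k\uparrow r_c$ and densities $\lambda_k$ at which $v>\rho$ for the radius $r_k$. By \eqref{Large}, a subsequence converges to some $\lambda\geq1$. Since $v<\rho$ is an open condition, it cannot hold at $(\lambda,r_c)$. So $\lambda$ is critical.
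\eop

\end{document}
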